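# Silent periodic rays and the Poisson relation for convex obstacles and convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet Laplacian outside several strictly convex obstacles in $\mathbb R^d$ and inside a strictly convex domain. By the Poisson relation, the wave trace can be singular for $t>0$ only at lengths of closed rays. We prove that the converse fails on a dense set. Every configuration of at least three obstacles satisfying the no-eclipse condition is a $C^\infty$-limit of configurations whose relative wave trace is smooth near infinitely many of these lengths. The same holds for the wave trace of strictly convex domains in the plane, and in every dimension $d\not\equiv3 \bmod 4$. The first result answers a question of Fang and Strohmaier for this class of obstacles. The second confirms, in a stronger form, an expectation of Koval and Vig, who obtained cancellation to finite order near ellipses.

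## 1. Introduction

Let $\Delta$ be the non-negative Laplace operator with Dirichlet boundary conditions on an open set $D\subset\mathbb R^d$, $d\ge2$, with smooth compact boundary $\Gamma$. Strict convexity will always mean that all principal curvatures are positive. We work in two settings.

**Definition 1.1.**

1. $\mathcal O_N$ is the class of exterior regions $D=M=\mathbb R^d\setminus\overline{\Omega_1\cup\dots\cup\Omega_N}$. The $\Omega_j$ are bounded, smooth, strictly convex obstacles with disjoint closures. They satisfy the *no-eclipse condition*: $\overline\Omega_k$ does not meet the convex hull of $\overline\Omega_i\cup\overline\Omega_j$ if $k\ne i,j$.
2. $\mathcal C$ is the class of bounded, smooth, strictly convex domains $D$.

Both classes carry the $C^\infty$ topology of the boundary.

If $D$ is bounded, with eigenvalues $\lambda_j^2$, its wave trace is the distribution $w_D(t)=\sum_j\cos(t\lambda_j)$. For an exterior region one sets
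$$
w_M(t)=\operatorname{Tr}\big(\cos(t\Delta_M^{1/2})\oplus0-\cos(t\Delta_0^{1/2})\big),
$$
where $\Delta_0$ is the free Laplacian. With $M_j=\mathbb R^d\setminus\overline\Omega_j$, the relative wave trace of [FS, HSW] is
$$
w_{\rm rel}=w_M-\sum_{j=1}^N w_{M_j}.
$$
Let $\operatorname{Lsp}(D)\subset(0,\infty)$ be the set of lengths of closed generalised rays. The Poisson relation [AM, GM, BGR] states that
$$
\operatorname{sing\,supp}(w_D)\cap(0,\infty)\subset\operatorname{Lsp}(D). \tag{1.1}
$$
A single strictly convex obstacle has no closed rays, so $w_{\rm rel}$ and $w_M$ have the same singularities for $t>0$. Following [KV], we call $T\in\operatorname{Lsp}(D)$ *silent* if $w_D$ is smooth near $T$.

Recovering lengths from spectral or scattering data by means of the wave trace requires equality in (1.1). Whether equality always holds is a well-known question; see [Z3] and the introduction of [KV]. Petkov and Stoyanov [PS] showed that for a residual set of boundaries the periodic rays are non-degenerate and distinct primitive rays have rationally independent lengths. Their contributions then cannot cancel. Fang and Strohmaier [FS, §3] asked when every length that does not come from an individual obstacle is a singularity of $w_{\rm rel}$.

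The closest result in the opposite direction is due to Koval and Vig [KV]. For each finite $k$ they construct small deformations of any ellipse whose wave trace is $C^k$ near a point of the length spectrum. They expect that $C^\infty$ can be reached.

In this paper we show that silent lengths exist, and that they can be created by an arbitrarily small perturbation of any given boundary. We prove that
$$
\operatorname{Lsp}(D)\setminus\operatorname{sing\,supp}(w_D)\quad\text{is infinite}
$$
for a dense set of $D$ in each of the following classes:

- $\mathcal O_N$, for all $N\ge3$ and all $d\ge2$;
- $\mathcal C$, for $d=2$ and more generally for all $d\not\equiv 3\bmod 4$.

The precise statements are Theorems 5.1 and 5.2. To our knowledge these are the first smooth Euclidean domains for which (1.1) is a strict inclusion. In $\mathcal O_N$, the inclusion asked about in [FS] therefore always holds for $N=2$, while for $N\ge3$ it holds on a residual set and fails on a dense set.

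The proof rests on two properties of the power series that a ray contributes to the wave trace. Its coefficients are real, up to a common phase and in a suitable variable. Moreover, its logarithm is almost additive along long hyperbolic rays. Any $k+3$ periodic rays satisfy a linear relation between their first $k+2$ logarithmic coefficients per period. By concatenation we turn this relation into two long rays with opposite signs and nearly equal coefficients per unit length. A small perturbation makes these coefficients equal, and Borel's construction matches all the others.

### 1.1. The function $\Xi$

The function $\Xi$ of [HSW], which determines the Casimir energy of the obstacles, satisfies
$$
\Xi(\lambda)=-2\int_0^\infty e^{\mathrm i\lambda t}\,w_{\rm rel}(t)\,\frac{\mathrm dt}{t},\qquad \operatorname{Im}\lambda>0,
$$
by [FS, §4]. The singularity at a length $T$ contributes $e^{\mathrm i\lambda T}$ times a series in $\lambda^{-1}$. It is shown in [FS] that this term is non-zero for the shortest length. Our result shows that infinitely many of the later terms can vanish to all orders.

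### 1.2. Wave-trace invariants

Writing the contribution of a ray as a multiple integral over the boundary goes back to Balian and Bloch [BB]. Zelditch [Z1, Z2] evaluated such integrals by Feynman graphs and observed that the highest boundary derivative enters each invariant linearly. Section 2 derives a version of this calculus in which the reality of the coefficients is visible. It uses the boundary trace of the wave kernel, as in [HZ].

The idea of cancelling rays with opposite phases by adjusting boundary jets is that of [KV], where the rays are nearly degenerate and close to an integrable system. Section 3 adapts standard arguments of Aubry–Mather theory [Ba, AMB].

### 1.3. Sign conventions and notations

**Rays.** The unit normal $\nu$ points into $D$. A *ray* is a sequence $(x_i)$ in $\Gamma$ whose chords lie in $D$, meet $\Gamma$ transversally, and obey the law of reflection. The angle with $\nu$ at $x_i$ is $\theta_i\in[0,\pi/2)$. A periodic ray with $q$ reflections may be an iterate, and we identify it with its cyclic shifts and its reversal. A ray is determined by any one of its chords.

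Near $x_i$ we write $\Gamma$ as a graph over its tangent plane, with coordinate $u_i\in\mathbb R^{d-1}$. Then $u=0$ is a critical point of the length $L(u)=\sum_i|x_{i+1}(u_{i+1})-x_i(u_i)|$. The Hessian $H$ is block tridiagonal, and the mixed second derivative of the length of a transversal chord is invertible.

To *raise $\Gamma$ by $f$ at $y$* means to displace the graph over $T_y\Gamma$ by $-f(u)\nu(y)$. To leading order this adds $2\cos\theta_i\,f(u_i)$ to $L$ for each $i$ with $x_i=y$.

**Signs.** We put
$$
\sigma=1,\quad\vartheta=-1\quad\text{in }\mathcal O_N,\qquad\qquad
\sigma=-1,\quad \vartheta=-(-\mathrm i)^{d-1}\quad\text{in }\mathcal C.
$$
Thus $\vartheta\in\{-1,\pm\mathrm i\}$, except in $\mathcal C$ with $d\equiv3\bmod4$, where $\vartheta=1$.

A ray is *definite* if $\sigma H\ge c$ for some $c>0$. A definite periodic ray has a unique smooth continuation to nearby boundaries, which we denote by the same letter. By uniqueness, its symmetries under shifts and reversal are preserved by continuation.

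**Generalised rays.** In $\mathcal O_N$ every closed generalised ray is a periodic ray, by the no-eclipse condition. In $\mathcal C$ it is either a periodic ray or a closed geodesic of $\Gamma$.

Closed generalised rays of bounded length have subsequences converging to closed generalised rays, also when the boundary varies along a convergent sequence. In $\mathcal O_N$ this holds because the number of reflections is bounded. In $\mathcal C$ one has $\cos\theta_{i+1}=\cos\theta_i\,(1+O(|x_{i+1}-x_i|))$, uniformly in the boundary. Along a subsequence, therefore, either all the cosines stay bounded below or they all tend to zero. In the second case the limit lies in $\Gamma$ and has normal acceleration, so it is a geodesic.

## 2. Singularity trace expansion at definite rays

Throughout we use the variable $\kappa=-\mathrm i\lambda$, where $\lambda\to+\infty$.

**Proposition 2.1.** *Suppose that all closed generalised rays of length $T$ are definite periodic rays. Let $\rho\in C_0^\infty(\mathbb R)$ equal one near $T$ and have sufficiently small support. Then*
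$$
\int e^{-\kappa t}\rho(t)\,w_D'(t)\,\mathrm dt\sim\sum_\gamma\vartheta^{\,q_\gamma}\,\kappa\,\exp\Big(\sum_{j\ge-1}b_j(\gamma)\kappa^{-j}\Big),\tag{2.1}
$$
*where the sum is over these rays, all $b_j(\gamma)$ are real, and $b_{-1}(\gamma)=-T$. The term belonging to $\gamma$ is the stationary phase expansion at $u=0$ of*
$$
m_\gamma(-1)^q\,\kappa\Big(\frac{\kappa}{2\pi}\Big)^{q(d-1)/2}\int e^{-\kappa L(u)}\Big(\sum_i h_i\Big)\prod_i p_i\;\mathrm du.\tag{2.2}
$$
*Here $m_\gamma\in[1/q,2]$ depends only on the symmetries of $\gamma$, and $p_i,h_i$ are formal series in $\kappa^{-1}$ depending on $(u_{i-1},u_i)$. Their coefficients $p_{i,l},h_{i,l}$ of $\kappa^{-l}$ are universal smooth real functions of the $(l+1)$-jets of $\Gamma$ at the two points. Moreover, $p_{i,0}>0$ and $\sum_ih_{i,0}(0)=T/2$.*

*Proof.* We may assume that $D$ is bounded. Indeed, for a sufficiently large ball $B_R$, finite propagation speed gives
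$$
w_M=w_{M\cap B_R}-w_{B_R}\quad\text{on }(0,T+1),\tag{2.3}
$$
and no closed ray of length less than $T+1$ in $B_R$ or in $M\cap B_R$ meets $\partial B_R$.

Let $\phi_j$ be real orthonormal eigenfunctions and set
$$
E(t,x,y)=\sum_j\lambda_j^{-1}\sin(t\lambda_j)\,\partial_\nu\phi_j(x)\,\partial_\nu\phi_j(y),\qquad x,y\in\Gamma.
$$
Rellich's identity $\int_\Gamma(x\cdot\nu)|\partial_\nu\phi_j|^2=-2\lambda_j^2$ gives
$$
w_D'(t)=\frac12\int_\Gamma(x\cdot\nu)\,E(t,x,x)\,\mathrm dS(x).\tag{2.4}
$$
By Green's formula, $E$ is for $t>0$ the convolution kernel of the map $g\mapsto\partial_\nu v$, where $v$ is the forward solution of the wave equation with boundary value $g$.

By propagation of singularities [MS], [H, Ch. 24], the wavefront set of $E$ in $t>0$ is contained in the set of pairs of boundary covectors joined by a generalised ray of length $t$. The frequency dual to $t$ does not vanish there. Consequently the singularity of (2.4) at $T$ is determined by $E$ microlocally near the reflection points of the closed rays of length $T$. There is one contribution for each reflection of each oriented primitive ray underlying them.

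At these points we use the parametrix for transversal reflection [GM], [H, §24.2]. Let $\Lambda_+$ and $\Lambda_-$ be the pseudodifferential operators that map the boundary value of a microlocally outgoing, respectively incoming, wave to its normal derivative. Let $K$ map the boundary value of an outgoing wave to its trace at the next point where it meets $\Gamma$.

A wave arriving with trace $g$ generates the outgoing wave with boundary value $-g$. The sum of the two waves has normal derivative $(\Lambda_--\Lambda_+)g$. Hence, microlocally,
$$
E\equiv-(\Lambda_--\Lambda_+)(-K)^q.\tag{2.5}
$$

We describe these operators after Fourier transform in $t$. Let $\zeta$ denote the symbol of $\kappa^{-1}\partial_u$. Call a symbol $\sum_l a_l(u,\zeta)\kappa^{-l}$ *admissible* if $a_l$ is a smooth real function of $\zeta$ and of the $(l+1)$-jet of $\Gamma$ at $u$. The composition formula
$$
\sum_\alpha\frac{\kappa^{-|\alpha|}}{\alpha!}\,\partial_\zeta^\alpha a\;\partial_u^\alpha a'
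$$
has real coefficients, and each derivative in $u$ costs a factor $\kappa^{-1}$. Admissible symbols are therefore closed under composition and transposition. For the same reason, an admissible operator applied to $e^{-\kappa|x-y|}$ times an admissible amplitude gives an expression of the same form.

Write $\Gamma$ locally as $x_d=f(u)$ and put $r=x_d-f(u)$. With $\nabla=\nabla_u$, the equation $(\Delta+\kappa^2)v=0$ becomes
$$
(1+|\nabla f|^2)\,\partial_r^2v-2\nabla f\cdot\nabla\partial_rv-(\nabla\!\cdot\!\nabla f)\,\partial_rv+\nabla\!\cdot\!\nabla v=\kappa^2v.
$$
The coefficients do not depend on $r$. At a transversal covector the characteristic equation has two simple real roots. Substituting $\partial_rv=\kappa Av$ and solving recursively gives two admissible symbols $A$. Thus $\kappa^{-1}\Lambda_\pm$ are admissible, with principal symbols $\mp\cos\theta$.

The free Green function has an expansion
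$$
G(x,y)\sim\frac1{2\kappa}\Big(\frac\kappa{2\pi|x-y|}\Big)^{(d-1)/2}e^{-\kappa|x-y|}\Big(1+\sum_{l\ge1}g_l\,(\kappa|x-y|)^{-l}\Big)
$$
with real $g_l$. By Kirchhoff's formula the kernel of $K$ is $\partial_{\nu_y}G-\Lambda^{t}_{+,y}G$. It therefore has the form
$$
\Big(\frac\kappa{2\pi}\Big)^{(d-1)/2}e^{-\kappa|x-y|}\,p(x,y;\kappa),\qquad p_0=\frac{\cos\theta_y}{|x-y|^{(d-1)/2}},
$$
with $p$ admissible. The kernel of $-\frac12(x\cdot\nu)(\Lambda_--\Lambda_+)K$ is this kernel multiplied by $\kappa h$, where $h$ is admissible and $h_0=-(x\cdot\nu)\cos\theta_x$.

Inserting (2.5) into (2.4), and absorbing the surface measure into $p$, gives (2.2). The two orientations of a ray contribute equally, because $E$ is symmetric in $x$ and $y$. The constant $m_\gamma$ is the number of distinct orientations divided by the order of iteration. If $e_i$ is the unit vector from $x_i$ to $x_{i+1}$, then
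$$
T=\sum_ix_i\cdot(e_{i-1}-e_i)=-2\sum_i(x_i\cdot\nu)\cos\theta_i,
$$
which proves the formula for $\sum_ih_{i,0}(0)$.

Finally, $H$ has signature $\sigma q(d-1)$. By stationary phase, (2.2) equals
$$
m_\gamma\,\vartheta^q\,\kappa\,e^{-\kappa T}\,|\det H|^{-1/2}\,\Big\langle e^{-\kappa(L-T-\frac12Hu\cdot u)}\Big(\sum_ih_i\Big)\prod_ip_i\Big\rangle,\tag{2.6}
$$
where $\langle\cdot\rangle$ is the formal Gaussian expectation with covariance $\kappa^{-1}H^{-1}$. This expectation is a real power series in $\kappa^{-1}$ with positive constant term. Taking its logarithm gives (2.1). ∎

Formula (2.6) defines $b_j(\gamma)$ for every definite periodic ray, whatever other rays have the same length. These numbers depend smoothly on the boundary.

**Proposition 2.2.** *Let $\gamma$ be a definite periodic ray.*

1. *For $j\ge0$, $b_j(\gamma)$ depends only on the $(2j+2)$-jets of $\Gamma$ at the reflection points.*
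2. *Let $y$ be a reflection point and $j\ge-1$. Raise $\Gamma$ at $y$ by $s\chi(u)|u|^{2j+2}$, where $\chi=1$ near $0$ and $\operatorname{supp}\chi$ contains no other reflection point. Then $b_l(\gamma)$ is unchanged for $l<j$, and at $s=0$*
$$
\partial_sb_j(\gamma)=-\sigma^{j+1}\sum_{i:\,x_i=y}2\cos\theta_i\;\mathbb E|Y_i|^{2j+2}\neq0.\tag{2.7}
$$
*Here $Y$ is the centred Gaussian vector with covariance $(\sigma H)^{-1}$. If $j\ge1$, then $b_j(\gamma)$ is an affine function of $s$.*

*Proof.* For $j=-1$ this is the first variation of length. For $j\ge0$ the ray does not move. The case $j=0$ follows by differentiating $-\frac12\log|\det H|$.

Let $j\ge1$, and count each $u$ in (2.6) as $\kappa^{-1/2}$. A Taylor term of degree $m$ of $p_{i,l}$ or $h_{i,l}$ has order $\kappa^{-l-m/2}$ and involves jets of order at most $l+m+1$. If it contributes to the coefficient of $\kappa^{-j}$, these jets have order at most $2j+1$.

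A Taylor term of degree $m\ge3$ of $\kappa L$ has order $\kappa^{1-m/2}$ and involves jets of order at most $m$. Thus the $(2j+2)$-jet enters the coefficient of $\kappa^{-j}$ only linearly, through the term of degree $2j+2$ of $L$, and does not enter the earlier coefficients. This term changes by $2s\sum_{x_i=y}\cos\theta_i|u_i|^{2j+2}$, which gives (2.7). ∎

The next statement expresses the locality of the $b_j$ along the ray.

**Proposition 2.3.** *Let the boundary range over a compact set. Consider a family of periodic rays for which the chord lengths and the $\cos\theta_i$ are bounded below and $c\le\sigma H\le C$ uniformly. For every $j\ge-1$ and $\eta>0$ there are an integer $R$ and a bounded continuous function $\Phi$ of finite jets of $\Gamma$ at $2R+1$ points such that*
$$
\Big|b_j(\gamma)-\sum_{i=1}^q\Phi(x_{i-R},\dots,x_{i+R})\Big|\le\eta q
$$
*for all rays in the family with $q$ sufficiently large.*

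*Proof.* The case $j=-1$ is clear. Put $X=1-\sigma H/C$, so that $\|X\|\le1-c/C$. Then
$$
H^{-1}=\frac\sigma C\sum_{m\ge0}X^m,\qquad\log(\sigma H)=\log C-\sum_{m\ge1}\frac{X^m}m.\tag{2.8}
$$
The matrix $X^m$ only connects sites at cyclic distance at most $m$, and its entries depend only on nearby reflection points. Hence the entries of $H^{-1}$ decay exponentially. Both series converge in the norm given by the maximal absolute row sum, uniformly in the ray.

Let
$$
W=-\kappa\big(L-T-\tfrac12Hu\cdot u\big)+\sum_i\log\big(p_i/p_{i,0}(0)\big).
$$
This is a sum of uniformly bounded Taylor series in the pairs $(u_{i-1},u_i)$. By the linked cluster expansion, each coefficient of $\log\langle e^W\rangle$ is a sum over finitely many connected graphs. Their vertices carry Taylor coefficients of $W$, their edges carry entries of $H^{-1}$, and the positions of the vertices are summed over the sites.

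Fix the position $i$ of one vertex and sum over the others along a spanning tree. The result is bounded uniformly in $i$ and $q$. If (2.8) is truncated at a sufficiently high order, it changes by an arbitrarily small amount and becomes a continuous function of the jets at boundedly many neighbours of $x_i$. The same truncation applies to $\log|\det H|=\operatorname{Tr}\log(\sigma H)$. The term $\sum_i\log p_{i,0}(0)$ is already local.

The remaining factor in (2.6) is $m_\gamma\sum_i\langle h_ie^W\rangle/\langle e^W\rangle$. Each quotient is a sum of connected graphs rooted at $i$, so its coefficients are bounded. The sum over $i$ has constant term $T/2$, which is comparable to $q$, and its other coefficients are $O(q)$. All coefficients of the logarithm of this factor are therefore $O(\log q)$. ∎

## 3. Families of definite rays

We now construct rays that can be concatenated freely. In this section the class is $\mathcal O_N$ with $N\ge3$, or $\mathcal C$. Words are formed from two letters $U$ and $V$, which stand for blocks of consecutive reflections.

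**Proposition 3.1.** *Every non-empty open subset of the class contains a non-empty open set $\mathcal U$ with the following property. For each $\Gamma\in\mathcal U$ and each $\omega\in\{U,V\}^{\mathbb Z}$ there is a ray $(x_i(\omega,\Gamma))_{i\in\mathbb Z}$ such that:*

1. *The letter $U$ accounts for two reflections and $V$ for a fixed odd number. Shifting the word shifts the ray accordingly.*
2. *Each $x_i(\omega,\Gamma)$ is continuous in $(\omega,\Gamma)$, and for each $\Gamma$ uncountably many of the rays are distinct.*
3. *The chord lengths and the $\cos\theta_i$ are bounded below, and $c\le\sigma H\le C$ on $\ell^2$, uniformly.*
4. *A ray does not change if $\Gamma$ is perturbed within $\mathcal U$ away from the closure of its set of reflection points.*

*Proof.* In $\mathcal O_N$ take the itineraries $U=(1,2)$ and $V=(1,2,3)$. Under the no-eclipse condition every bi-infinite itinerary without immediate repetitions belongs to exactly one ray, and the $\cos\theta_i$ are uniformly bounded below; see [I, PS]. Continuity follows from uniqueness and compactness. The Hessian is the sum of a non-negative matrix, coming from convexity of the Euclidean distance, and of diagonal blocks equal to $2\cos\theta_i$ times the second fundamental form. This proves (3).

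In $\mathcal C$ we proceed in three steps.

*The diameter.* Let $a_0,a_1$ be the endpoints of a diameter, of length $\ell$. Move $\Gamma$ slightly inwards by a non-negative function that vanishes only at $a_0,a_1$ and has non-degenerate minima there. Then
$$
\ell-|x-y|\ge c\operatorname{dist}\big((x,y),\{(a_0,a_1),(a_1,a_0)\}\big)^2.\tag{3.1}
$$
Put $\bar x_i=a_{i\bmod2}$ and $\mathcal E(x)=\sum_i(\ell-|x_{i+1}-x_i|)$. By (3.1) the ray $\bar x$ is definite. Also, any sequence with $\mathcal E<\infty$ is asymptotic at each end to $\bar x$ or to its shift by one.

*A connecting ray.* Minimise $\mathcal E$ over the sequences that are asymptotic to $\bar x_i$ as $i\to-\infty$ and to $\bar x_{i+1}$ as $i\to+\infty$. Fix a small $\eta>0$. Translate a minimising sequence by even shifts so that the first index with $|x_i-\bar x_i|\ge\eta$ is $0$ or $1$, and let $z$ be a pointwise limit of a subsequence.

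Then $z$ is asymptotic to $\bar x$ at $-\infty$. Suppose it were asymptotic to $\bar x$ at $+\infty$ as well. Replacing the members of the minimising sequence by $\bar x$ to the left of a large fixed index would then lower $\mathcal E$ by a fixed positive amount, which is impossible. Hence $z$ lies in the class, and it is a minimiser by Fatou's lemma.

Consecutive points of $z$ are distinct. Otherwise, moving one of two coincident points would lengthen their chord at unit rate and shorten the adjacent chord at a smaller rate, if at all. So $z$ is a ray. Its Hessian satisfies $-H\ge0$, and the essential spectrum of $-H$ is positive because $\bar x$ is definite.

Choose $z_i\notin\{a_0,a_1\}$. This point is isolated among the reflection points of $z$. Raise $\Gamma$ there by $-s\chi(u)|u|^2$, with $s>0$ small. The kernel of the new Hessian consists of elements $v$ of the old kernel with $v_i=0$. By non-negativity, the parts of such a $v$ to the left and to the right of $i$ both lie in the kernel. Each part vanishes at two consecutive sites, and hence vanishes identically. Thus $z$ is now definite.

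*Concatenation.* For large $m$ put $U=(a_0,a_1)$ and $V=(z_{-2m},\dots,z_{2m})$. Both blocks begin near $a_0$ and end near $a_1$. Any concatenation therefore satisfies the law of reflection up to an error $o(1)$ as $m\to\infty$, uniformly in the word.

Each window of length $m$ in a concatenation is $o(1)$-close to a window of $z$ or of $\bar x$. A tridiagonal matrix with bounded entries differs by $O(1/m)$ from $1/m$ times the sum of its compressions to all such windows. Hence $-H\ge c>0$ for all concatenations, uniformly for large $m$.

By (2.8), $H^{-1}$ is uniformly bounded on $\ell^\infty$. The implicit function theorem in $\ell^\infty$ now gives a unique ray in a fixed small ball about each concatenation, for all boundaries in a neighbourhood $\mathcal U$. The ray is arbitrarily close to the concatenation if $m$ is large and $\mathcal U$ is small. Properties (1), (3), (4) and continuity follow from this construction and from uniqueness.

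It remains to distinguish the rays. Let $i_0$ be the first index at which $z_i$ has maximal distance from $\{a_0,a_1\}$. Suppose the forward halves of two words first differ where one has $V$ and the other has $U$. At the position of $z_{i_0}$ in that block $V$, the other concatenation has $a_0$, $a_1$, or some $z_i$ with $i<i_0$. These two points are a distance apart that is bounded below independently of $m$. The two rays are therefore distinct. ∎

For a finite word $A$, we also write $A$ for the periodic ray obtained by repeating it, with period given by one copy of $A$. Its Hessian obeys the bounds in (3).

**Corollary 3.2.** *The limit $B_j(A)=\lim_{n\to\infty}b_j(A^n)/n$ exists and is continuous in $\Gamma\in\mathcal U$. Let $W_n$ be a concatenation of powers $A_i^{n_i}$ of finitely many fixed words, with $n_i=c_in+O(1)$ and $c_i>0$, and of boundedly many further letters. Then*
$$
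\frac1n\,b_j(W_n)\longrightarrow\sum_ic_iB_j(A_i).
$$
*Both limits are uniform on compact subsets of $\mathcal U$.*

*Proof.* Apply Proposition 2.3. By uniform continuity of $x_i(\omega,\Gamma)$, all but boundedly many terms of $\sum\Phi$ for $W_n$ are within $\eta$ of the corresponding terms for one of the rays $A_i$. The same estimate shows that $b_j(A^n)/n$ is uniformly Cauchy. ∎

**Corollary 3.3.** *For every countable compact set $Z\subset\Gamma$ there is a finite word whose ray has a reflection point outside $Z$.*

*Proof.* Otherwise, since periodic words are dense, all rays of the family would have their reflection points in $Z$. A ray is determined by two consecutive points, so the family would be countable. ∎

## 4. Cancellation of wave-trace invariants

From now on we assume that $\vartheta\in\{-1,\pm\mathrm i\}$, and we fix $\mathcal U$ as in Proposition 3.1.

**Definition 4.1.** A *system* is a finite list of pairs $(\gamma_l,\gamma_l')$, $1\le l\le r$, of definite periodic rays with the following properties.

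1. Their numbers of reflections satisfy $\vartheta^{q_l}=-\vartheta^{q_l'}$.
2. The ray $\gamma_l$ has a reflection point $y_l$ that lies neither on $\gamma_l'$ nor on an earlier pair.
3. The ray $\gamma_l'$ has a reflection point that does not lie on an earlier pair.

The system is *matched to order $k$* if $b_j(\gamma_l)=b_j(\gamma_l')$ for $-1\le j\le k$ and all $l$. We write $T_l$ for the length of $\gamma_l$, and $Z$ for the set of all reflection points of the system. A pair is *isolated* if no other closed generalised ray has length $T_l$.

Being a system is an open condition on the boundary. So is being isolated, by non-degeneracy and the compactness property in Section 1.3.

**Proposition 4.2.** *Let $\Gamma\in\mathcal U$ carry a system, possibly empty, that is matched to order $k\ge0$. After an arbitrarily small perturbation supported away from $Z$, the system can be extended by one pair and remains matched to order $k$. The new length can be taken arbitrarily large.*

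*Proof.* We choose finite words $A_1,\dots,A_{k+3}$ inductively. Let $Z_m$ consist of $Z$ and of the reflection points of the rays
$$
\cdots A_iA_i\,V^e\,A_{i'}A_{i'}\cdots,\qquad i,i'<m,\quad0\le e\le3.
$$
This set is countable. It is compact, because its accumulation points lie on the periodic rays $A_i$, which are included. By Corollary 3.3 we can choose $A_m$ with a reflection point $z_m\notin Z_m$.

The vectors $B(A_i)=(B_{-1}(A_i),\dots,B_k(A_i))$ lie in $\mathbb R^{k+2}$. Hence, for some $m\le k+3$,
$$
B(A_m)=\sum_{i<m}c_iB(A_i).\tag{4.1}
$$
At least one $c_i$ is positive, since $B_{-1}$ is always negative. Define
$$
\gamma^{(n)}=A_m^n\prod_{c_i<0}A_i^{\lfloor n|c_i|\rfloor},\qquad
\gamma'^{(n)}=V^{e}\prod_{c_i>0}A_i^{\lfloor nc_i\rfloor}.
$$
The block $V$ has odd length and $\vartheta\in\{-1,\pm\mathrm i\}$. We can therefore choose $e=e(n)\in\{0,1,2,3\}$ so that condition (1) of Definition 4.1 holds.

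Let $O$ be a neighbourhood of $z_m$ whose closure avoids $Z_m$ and the other reflection points of $A_m$. Take $\chi$ supported in $O$ and equal to one near $z_m$. Let $\Gamma_s$ be obtained by raising $\Gamma$ at $z_m$ by
$$
\chi(u)\sum_{j=-1}^ks_j|u|^{2j+2}.
$$
This does not affect the given system or the rays $A_i$ with $i<m$. By Corollary 3.2 and (4.1),
$$
F^{(n)}(s):=\frac1n\big(b_j(\gamma^{(n)})-b_j(\gamma'^{(n)})\big)_{j=-1}^k\longrightarrow F(s):=B(A_m;\Gamma_s)-B(A_m;\Gamma),
$$
uniformly for small $s$.

We claim that there are arbitrarily small boxes $\prod_j[-\epsilon_j,\epsilon_j]$ on which each $F_j$ has strictly opposite signs on the two faces $s_j=\pm\epsilon_j$.

For $j=-1$, the function $F_{-1}$ vanishes on $s_{-1}=0$ and has negative derivative in $s_{-1}$. So the claim for this component holds on every small box.

For $j\ge0$, restrict to $s_{-1}=\dots=s_{j-1}=0$. By Proposition 2.2, $F_j$ then depends only on $s_j$. Apply (2.7) to $A_m^n$. There are at least $n$ visits to $z_m$, and $\sigma H\le C$. So $\partial_{s_j}b_j(A_m^n)/n$ has a fixed sign and is bounded away from zero, uniformly in $n$ and in small $s_j$. Thus $F_j$ is strictly monotone in $s_j$ and vanishes at $s_j=0$. Now choose $\epsilon_k,\epsilon_{k-1},\dots,\epsilon_{-1}$ in this order, each sufficiently small in terms of those already chosen. The claim follows from the uniform continuity of $F$.

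For large $n$, the continuous map $F^{(n)}$ has the same signs on the faces. By the Poincaré–Miranda theorem it has a zero in the box. At this zero the new pair is matched to order $k$.

It remains to check conditions (2) and (3). As $n\to\infty$, the reflection points of $\gamma'^{(n)}$ on $\Gamma$ accumulate only on $Z_m$. For large $n$ they avoid $\overline O$, so they do not move with $s$. On the other hand, $\gamma^{(n)}$ has a reflection point in $O$. Finally, if $c_i>0$, then $\gamma'^{(n)}$ has a reflection point close to $z_i\notin Z$. ∎

We must now remove all other closed rays of the same length. We begin with those that use only the points of $Z$.

**Proposition 4.3.** *Let $\Gamma$ carry a system of $r$ pairs matched to order $k\ge0$. After an arbitrarily small perturbation the system is still matched to order $k$, and $\gamma_r,\gamma_r'$ are the only periodic rays of length $T_r$ with all their reflection points in $Z$.*

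*Proof.* Let $\mathcal S$ be the set of boundaries in a small neighbourhood of $\Gamma$ on which the system is matched to order $k$. At a point of $\mathcal S$, let $f_{j,l}$ be the deformation $\chi|u|^{2j+2}$ at $y_l$, with support avoiding the rest of $Z$. By Proposition 2.2, the derivatives of the functions $b_j(\gamma_l)-b_j(\gamma_l')$ along the $f_{j,l}$ form a triangular matrix with non-zero diagonal. By the implicit function theorem, every deformation that satisfies the linearised matching equations is tangent to a curve in $\mathcal S$.

Prescribe covectors $t_y$ for $y\in Z$, and take a deformation $f$ with $f(y)=0$ and $\mathrm df(y)=t_y$. It satisfies the linearised equations with $j=-1$. Adding multiples of the $f_{j,l}$ with $j\ge0$ solves the remaining equations without changing its 1-jets on $Z$. Hence *every choice of $(t_y)$ is realised by a curve in $\mathcal S$.*

Choose a point of $\mathcal S$ at which the cardinality of $Z$ is maximal. On a neighbourhood $\mathcal S'$ of it in $\mathcal S$, distinct reflection points remain distinct and coincident ones remain coincident. Along the curves just constructed, each $y\in Z$ therefore has a well-defined velocity $v_y\in T_y\Gamma$. This velocity depends linearly on $t$, because the rays are non-degenerate.

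Let $(y_-,y,y_+)$ be consecutive points of a ray in the system. Differentiating the law of reflection gives
$$
P_-v_{y_-}+Qv_y+P_+v_{y_+}+2\cos\theta\;t_y=0,\tag{4.2}
$$
where $Q$ is a diagonal block of the Hessian and $P_\pm$ are the invertible mixed derivatives of the two chord lengths. Thus $v=0$ implies $t=0$. Since $t$ and $v$ range over spaces of the same dimension, *every choice of $(v_y)$ occurs.*

Suppose that another triple $(y_-',y,y_+')$ of points of $Z$, with transversal chords, obeys the law of reflection on an open subset of $\mathcal S'$. It then satisfies an equation of the form (4.2) as well. Eliminating $t_y$ gives a linear relation that holds for all $v$. If $y_+'\notin\{y_-,y_+\}$, then $v_{y_+'}$ occurs in this relation with an invertible coefficient, which is impossible. The coefficient is merely doubled when $y_-'=y_+'$.

Consequently, for each triple whose second chord is not a chord of the system, the law of reflection holds only on a locally closed subset of $\mathcal S'$ with empty interior. There are finitely many triples. On an open dense subset of $\mathcal S'$, every periodic ray with reflection points in $Z$ therefore shares a chord with a ray of the system. It is then an iterate of the primitive ray underlying that ray.

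Finally, raise the boundary at a point of $\gamma_r'$ that is not on an earlier pair, and restore the matching equations at $y_r$. This changes $T_r$ with non-zero derivative and leaves the earlier pairs fixed. So we can arrange that $T_r$ is not a multiple of the primitive length of any earlier ray. ∎

**Proposition 4.4.** *Suppose that the conclusion of Proposition 4.3 holds. There is a smooth perturbation, arbitrarily small in $C^{2k+3}$, after which the system is matched to all orders and the pair $(\gamma_r,\gamma_r')$ is isolated.*

*Proof.* For $j=k+1,k+2,\dots$, and for each $j$ in the order $l=1,\dots,r$, raise the boundary at $y_l$ by
$$
s_{j,l}\,\chi(u/\epsilon_{j,l})\,|u|^{2j+2}.
$$
By Proposition 2.2 there is a unique $s_{j,l}$ that gives $b_j(\gamma_l)=b_j(\gamma_l')$. It does not depend on the small number $\epsilon_{j,l}$, and the equalities obtained earlier are preserved.

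This correction has $C^{2j+1}$ norm $O(|s_{j,l}|\,\epsilon_{j,l})$. If the $\epsilon_{j,l}$ decrease fast enough, the corrections are summable in $C^\infty$ and their sum is arbitrarily small in $C^{2k+3}$. Each $b_j$ depends on a finite jet, so the system is now matched to all orders. The points of $Z$ and the normals there have not moved, so the conclusion of Proposition 4.3 still holds.

Choose $\mu\in C^\infty(\Gamma)$ that is positive outside $Z$ and vanishes to infinite order on $Z$. Put $\Gamma_s=\{x-s\mu(x)\nu(x)\}$ for small $s$. The rays of the system and all their invariants are independent of $s$.

Fix $q$ and regard the length $L(s,x)$ of a closed polygon on $\Gamma_s$ as a function of $s$ and $x\in\Gamma^q$. At a periodic ray with a reflection point outside $Z$, the first variation formula gives $\partial_sL>0$. The set
$$
\{(s,x): L(s,x)=T_r,\ \partial_sL(s,x)\ne0\}
$$
is a smooth hypersurface. Such rays of length $T_r$ are critical points of its projection to the $s$-axis. By Sard's theorem there are none for almost every $s$, simultaneously for all $q$.

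In $\mathcal C$ we must also exclude closed geodesics of $\Gamma_s$. Those of length $T_r$ are critical points, at a fixed level, of the energy on a finite-dimensional manifold of broken geodesics. The $s$-derivative of the energy is positive at each of them, because the second fundamental form is positive and $\mu>0$ outside a finite set. The same application of Sard's theorem removes them for almost every $s$. Any sufficiently small $s$ outside these null sets has the required properties. ∎

## 5. The Poisson relation

**Theorem 5.1.** *Let $d\ge2$ and $N\ge3$. There is a $C^\infty$-dense set of $M\in\mathcal O_N$ for which there are lengths $T_1<T_2<\dots\to\infty$ of non-degenerate periodic rays such that $w_M$ and $w_{\rm rel}$ are smooth near every $T_r$.*

**Theorem 5.2.** *Let $d\ge2$ and $d\not\equiv3\bmod4$. There is a $C^\infty$-dense set of smooth strictly convex domains $D\subset\mathbb R^d$ for which there are lengths $T_1<T_2<\dots\to\infty$ of non-degenerate periodic rays such that $w_D$ is smooth near every $T_r$.*

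In both theorems each $T_r$ is an isolated point of the length spectrum and is the length of exactly two periodic rays, up to orientation.

*Proof of Theorems 5.1 and 5.2.* In both cases $\vartheta\in\{-1,\pm\mathrm i\}$. Given a non-empty open set of boundaries, choose $\mathcal U_0$ inside it as in Proposition 3.1, and choose $\Gamma_0\in\mathcal U_0$. We identify nearby boundaries with normal graphs over $\Gamma_0$, and so with points of a complete metric space.

Suppose that $\Gamma_r\in\mathcal U_r$ carries a system of $r$ pairs matched to all orders, and that all these pairs are isolated throughout the open set $\mathcal U_r$. Choose $k$ so large that $\mathcal U_r$ contains a $C^{2k+3}$-ball about $\Gamma_r$. Propositions 4.2, 4.3 and 4.4 give $\Gamma_{r+1}\in\mathcal U_r$ carrying a system with one more pair. This system is matched to all orders, the new pair is isolated, and we may assume that $T_{r+1}>T_r+1$.

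Choose a neighbourhood $\mathcal U_{r+1}$ of $\Gamma_{r+1}$ with diameter at most $2^{-r}$ and closure contained in $\mathcal U_r$. We take it so small that the extended system persists, the new pair stays isolated, and $T_{r+1}>T_r+1$ throughout $\mathcal U_{r+1}$.

The boundaries $\Gamma_r$ converge in $C^\infty$ to a boundary $\Gamma$ that lies in every $\mathcal U_r$. All the pairs are isolated for $\Gamma$. By continuity, $b_j(\gamma_r)=b_j(\gamma_r')$ for all $j$ and $r$.

Apply Proposition 2.1 at $T=T_r$. The right-hand side of (2.1) is
$$
\big(\vartheta^{q_r}+\vartheta^{q_r'}\big)\,\kappa\,\exp\Big(\sum_{j\ge-1}b_j(\gamma_r)\kappa^{-j}\Big)=0.
$$
Hence the Fourier transform of $\rho w_D'$ decays rapidly on one half-line. Since $w_D$ is real, we may take $\rho$ real and conclude that it decays rapidly on both. Thus $w_D$ is smooth near $T_r$. In $\mathcal O_N$ the same holds for $w_{\rm rel}$, because the $w_{M_j}$ are smooth for $t>0$. ∎

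The number of obstacles in Theorem 5.1 is optimal. For $N=2$ the closed rays are the iterates of a single bouncing ball orbit, so the sum in (2.1) has only one term and no length is silent.

**Corollary 5.3.** *In every dimension $d\ge2$ there is a bounded connected domain with smooth boundary for which the Poisson relation is a strict inclusion.*

*Proof.* Take $M$ from Theorem 5.1 and $D=M\cap B_R$ with $R$ large. By (2.3), $w_D$ is smooth near $T_1$, and $T_1\in\operatorname{Lsp}(D)$. ∎

**Remark 5.4.** Our argument does not cover convex domains when $d\equiv3\bmod4$, since all definite rays then contribute with the same sign. Nor does it decide whether every length of a bounded domain can be silent, a question attributed to Colin de Verdière in [KV].
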